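\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\SL}{SL}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ft}{\mathfrak t}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Anti-self-dual Einstein fillings of Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

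\begin{abstract}
We prove that no conformal structure on the 3-torus is the conformal infinity of an anti-self-dual Poincar\'e--Einstein 4-manifold. The same holds for every orientable flat 3-manifold with positive first Betti number. We also prove that if one boundary component of an anti-self-dual Poincar\'e--Einstein manifold is Seifert fibred, then it is the only component and it carries the fundamental group. These are conclusions of the Witten--Yau theorem, obtained here with no hypothesis on the conformal structure. Both results need only that the natural closed 2-form on the twistor space be symplectic. For Einstein metrics this amounts to the inequality $W^+<\Id$, and the AdS soliton shows that for the torus the constant is sharp.
\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}

Let $\overline X$ be a compact connected oriented 4-manifold with non-empty boundary, interior $X$ and boundary defining function $x$. A metric $g$ on $X$ is \emph{conformally compact} if $\bar g=x^2g$ extends to a smooth metric on $\overline X$. The induced conformal structure on the boundary is its \emph{conformal infinity}. If in addition $\Ric(g)=-3g$, then $g$ is \emph{Poincar\'e--Einstein}. It is \emph{anti-self-dual} if the self-dual Weyl curvature $W^+\colon\Lambda^+\to\Lambda^+$ vanishes.

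LeBrun \cite{LeBrun} showed that every real-analytic conformal 3-manifold is the conformal infinity of an anti-self-dual Einstein metric defined on a collar. Complete examples exist on the ball \cite{Pedersen,Biquard}, on resolutions of many cyclic quotient singularities \cite{CS}, and on certain disc bundles over surfaces \cite{GLT}. In all of these the boundary is a Seifert manifold. This article concerns two global questions. Which closed 3-manifolds bound such a metric, for \emph{some} conformal structure and \emph{some} $X$? And which can be one of several boundary components? We answer the first question for the torus and four of the five other orientable flat manifolds, and the second for all Seifert manifolds.

The Einstein equations enter only through the twistor space. This is the 2-sphere bundle $\pi\colon Z\to X$ of orthogonal complex structures on the tangent spaces which induce the given orientation; equivalently, it is the unit sphere bundle of $\Lambda^+$. The vertical tangent bundle $V\subset\pi^*\Lambda^+$ inherits a connection by projection of the Levi-Civita connection. Its curvature is a closed 2-form $\omega$ on $Z$, introduced by Reznikov \cite{Reznikov}. (We take this description from \cite{FP} and \cite[\S2.1]{FineLimits}.) At $z\in Z$ the vertical and horizontal spaces are $\omega$-orthogonal. On the first, $\omega$ is the area form. On the second it is a fixed non-zero multiple of the 2-form $\Rm(z)$.

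\begin{definition}
We say that $(X,g)$ has \emph{symplectic twistor space} if $\omega$ is non-degenerate.
\end{definition}

When $\Ric(g)=-3g$, the form $\Rm(z)=W^+(z)-z$ is self-dual, and so is non-degenerate as soon as it is non-zero. The twistor space is therefore symplectic precisely when $1$ is nowhere an eigenvalue of $W^+$. For a Poincar\'e--Einstein metric $W^+$ tends to zero at infinity, so this is the inequality $W^+<\Id$ studied in \cite{FineChiral}. In particular, anti-self-dual Poincar\'e--Einstein metrics have symplectic twistor spaces.

In our first result the Seifert fibration may have exceptional fibres, and its base need not be orientable.

\begin{theorem}\label{thm-seifert}
Let $(X,g)$ be conformally compact with symplectic twistor space. Suppose that a component $Y$ of $\partial\overline X$ has a Seifert fibration $Y\to B$. Then:
\begin{enumerate}
\item $Y$ is the whole boundary, and $\pi_1(Y)\to\pi_1(\overline X)$ is surjective.
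\item Every class in $H^1(Y;\R)$ pulled back from $B$ extends over $\overline X$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-flat}
Let $(X,g)$ be conformally compact with symplectic twistor space. Then no component of $\partial\overline X$ is diffeomorphic to a flat 3-manifold with $b_1>0$. In particular, no conformal structure on $T^3$ is the conformal infinity of an anti-self-dual Poincar\'e--Einstein manifold.
\end{theorem}

Some hypothesis on $Y$ is needed in Theorem~\ref{thm-seifert}. If $(Y,h)$ is a closed hyperbolic 3-manifold, then $\dd t^2+\cosh^2(t)h$ is a conformally compact hyperbolic metric with two boundary components. In Theorem~\ref{thm-flat} it matters that every end is conformally compact. The hyperbolic metric on $\R\times T^3$ has one conformally compact end and one cusp, and Li and Liu \cite[Theorem~1.3]{LiLiu} have found infinite families of anti-self-dual Einstein metrics with these two kinds of end.

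\subsection{Applications and earlier work}

Theorem~\ref{thm-flat} gives a curvature bound for \emph{all} Einstein fillings of the torus. It suffices to apply the theorem with each orientation of $X$.

\begin{corollary}\label{cor-weyl}
Let $(X,g)$ be a Poincar\'e--Einstein 4-manifold with a boundary component diffeomorphic to $T^3$. Then each of $W^+$ and $W^-$ has the eigenvalue $1$ at some point of $X$.
\end{corollary}

The resulting lower bound on the largest eigenvalue is attained. The AdS soliton is the Poincar\'e--Einstein metric on $\R^2\times T^2$ given by
\[
\frac{\dd\rho^2}{\rho^2-\rho^{-1}}+(\rho^2-\rho^{-1})\,\dd\psi^2+\rho^2g_{T^2},
\qquad \rho\geq1,\quad \psi\in\R/\tfrac{4\pi}{3}\Z ,
\]
where $g_{T^2}$ is flat. For this metric both $W^+$ and $W^-$ have eigenvalues $\rho^{-3}(1,-\frac12,-\frac12)$.

Theorem~\ref{thm-seifert} determines the first Betti number of the filling in almost every case.

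\begin{corollary}
In the situation of Theorem~\ref{thm-seifert}, we have $b_1(X)=b_1(B)$, unless the surface underlying $B$ is a sphere and the fibration has Euler number zero.
\end{corollary}

Indeed, $H^1(\overline X;\R)$ injects into $H^1(Y;\R)$, with image containing $H^1(B;\R)$. The last two spaces are equal unless $B$ is orientable and the Euler number vanishes. In that case any class $c$ not pulled back from $B$ is non-zero on the fibre. If $B$ has positive genus, there are then $a,b\in H^1(B;\R)$ with $\int_Ya\wedge b\wedge c\neq0$, and by Stokes's theorem $c$ does not extend. The exception is needed for the hyperbolic metric on $S^1\times B^3$.

The first part of Theorem~\ref{thm-seifert} should be compared with the theorem of Witten and Yau \cite{WY}, as extended by Cai and Galloway \cite{CG}. They reach the same conclusion for Poincar\'e--Einstein metrics in any dimension, provided that the conformal structure on $Y$ has non-negative Yamabe constant. An aspherical Seifert manifold has no such conformal structures other than flat ones, and every 3-manifold has conformal structures of negative type. Theorem~\ref{thm-seifert} applies to all of these, at the price of the inequality $W^+<\Id$.

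Obstructions to anti-self-dual fillings were found by Hitchin \cite{Hitchin} and sharpened by Gursky, McKeown and Tyrrell \cite{GMT}. They compare the $\eta$-invariant of a given conformal structure with the signature of a given 4-manifold. Theorem~\ref{thm-flat} differs in that neither is fixed in advance.

Our method belongs to the study of symplectic fillings. The use of holomorphic spheres to prove that a boundary is connected is due to McDuff \cite{McDuff}; a version for non-compact manifolds of bounded geometry appears in \cite{ABW}. The closest precedents are the work of Bowden, Gironella and Moreno \cite{BGM} and of Geiges, Kwon and Zehmisch \cite{GKZ} on fillings of the unit cotangent bundle of $T^n$, among other contact manifolds. From them we take the idea of closing up a cotangent direction to a sphere and transporting cycles along the resulting curves. Their theorems concern strong fillings. A twistor space is never one, because $\omega$ has non-zero integral over the twistor fibres, even those near infinity. We must also allow for exceptional fibres and for torus actions which are defined only on a cover. For these reasons we give the argument in full.

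\begin{remark}
Theorem~\ref{thm-flat} omits one orientable flat 3-manifold, that of Hantzsche and Wendt, and we do not settle this case. We can say that any filling with symplectic twistor space is simply connected. The manifold is Seifert fibred, and its fundamental group is solvable with abelianisation $(\Z/4)^2$. So by Theorem~\ref{thm-seifert}, a filling which is not simply connected has a double cover with connected boundary. Each connected double cover of the Hantzsche--Wendt manifold has $b_1=1$, which contradicts Theorem~\ref{thm-flat}.
\end{remark}

\section{Proof of Theorems~\ref{thm-seifert} and~\ref{thm-flat}}

Here is the argument in outline. The end of $Z$ over $Y$ looks like the end of $T^*Y$, with a lower order term added to the canonical symplectic form. This description does not involve the conformal infinity, and so a circle action on $Y$ gives a Hamiltonian action on the end, whether or not $g$ has any symmetry. We make a symplectic cut. In the resulting 6-manifold $M$, the end over $Y$ is replaced by one which is fibred by holomorphic spheres. These spheres are regular, and their deformations pass through every point of $M$. They have fixed area and must all meet the region where the cut was made, so there is no room for another end. Moreover, the spheres through a null-homologous loop sweep out a null-homologous 3-cycle, and this gives the statement about $H^1$. When $Y=T^3$ we find that all of $H^1(Y;\R)$ extends over $\overline X$, which is absurd. For the other flat manifolds we cut by a 2-torus in place of a circle.

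In \S\ref{sec-ends} we put the ends of $Z$ in a normal form. In \S\ref{sec-cut} we construct $M$, and in \S\ref{sec-spheres} we study its holomorphic spheres. The theorems are deduced in \S\ref{sec-finish}.

\subsection{The ends of the twistor space}\label{sec-ends}

Let $Y$ be a boundary component. Choose any Riemannian metric on $Y$; it need bear no relation to $g$. Write $r$ for the norm on $T^*Y$, $\lambda$ for the tautological 1-form and $S^*Y$ for the unit sphere bundle. Forms and functions on $S^*Y$ are pulled back to $T^*Y\setminus0$ by radial projection.

Fix a metric $g_1$ on $S^*Y$. We call $(\dd r/r)^2+g_1$ the \emph{cylindrical metric} on $T^*Y\setminus0$, and $r$ times this the \emph{cone metric}. By homogeneity, $\dd\lambda$ is bounded and uniformly non-degenerate in the cone metric. A 2-form which is bounded in the cylindrical metric is $O(r^{-1})$ in the cone metric.

The next lemma is close in spirit to the collar deformations of weak fillings in \cite{MNW}.

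\begin{lemma}\label{lem-end}
Suppose that $\omega$ is symplectic. Let $\tau$ be the curvature form of any metric connection on the vertical tangent bundle of $S^*Y\to Y$, suitably oriented. Then $\omega$ can be changed over a collar of $Y$, remaining symplectic, so that the end of $Z$ over $Y$ is identified with
\[
\big(\{r>R_0\}\subset T^*Y,\ \dd\lambda+\tau\big)
\]
for some $R_0$. The identification respects the projections to $Y$.
\end{lemma}

\begin{proof}
The twistor space depends only on the conformal class, so $Z$ is the interior of the twistor space $\overline Z$ of $\bar g$. Write $\bar\omega$ for the Reznikov form of $\bar g$, which is smooth on $\overline Z$. Define a smooth 1-form on $\overline Z$ by $\beta_z=\dd x\circ z\circ\dd\pi$.

Put $\varphi=-\log x$. In the direction $v$, the Levi-Civita connections of $g=e^{2\varphi}\bar g$ and $\bar g$ differ by a multiple of the identity plus the skew endomorphism
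\[
K_v(w)=\dd\varphi(w)v-\bar g(v,w)\overline\nabla\varphi .
\]
The action of a skew endomorphism $K$ on $\Lambda^+$, projected to $V_z=z^\perp$, is an infinitesimal rotation by a fixed non-zero multiple of $\tr(Kz)$. Since $\tr(K_vz)=2\,\dd\varphi(zv)$, the two connections on $V$ differ by a multiple of $\beta/x$. Hence, for a universal constant $c\neq0$,
\[
\omega=\bar\omega+c\,\dd(\beta/x).
\]

Flow along a lift of $\overline\nabla x/|\overline\nabla x|^2$ to get a collar $[0,\epsilon)\times\overline Z|_Y$. As $z$ is skew, $\beta(\partial_x)=0$. So $\beta=\beta_0+x\beta_1$, where $\beta_0$ is pulled back from $\overline Z|_Y$ and $\beta_1$ is smooth up to $x=0$. The map $z\mapsto(\dd x\circ z)|_{TY}$ takes each twistor fibre over $Y$ diffeomorphically to a round sphere, for $\bar g$, in the cotangent space. It follows that
\[
(x,z)\longmapsto\frac cx\,(\dd x\circ z)|_{TY}
\]
identifies the open collar with a neighbourhood of infinity in $T^*Y$, and pulls $\lambda$ back to $c\beta_0/x$. Under this identification $\omega=\dd\lambda+\kappa$, where $\kappa=\bar\omega+c\,\dd\beta_1$ is closed and smooth up to $x=0$.

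Along the boundary, $V$ is identified with the vertical tangent bundle of $S^*Y$, which we orient accordingly. Then $\kappa$ and $\tau$ are cohomologous, so $\kappa=\tau+\dd\eta$ with $\eta$ smooth up to $x=0$. Let $\chi$ be a cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and consider
\[
\dd\lambda+\tau+\dd\big(\chi(r/R)\eta\big).
\]
This is $\omega$ where $r\leq R$, and has the required form where $r\geq2R$. The last two terms are bounded in the cylindrical metric, uniformly in $R$. So the form is non-degenerate once $R$ is large.
\end{proof}

We apply Lemma~\ref{lem-end} at every boundary component, and continue to write $\omega$ for the result. Far out on each end, $\omega$ uniformly tames any dilation-invariant almost complex structure compatible with $\dd\lambda$. The cone metric has bounded curvature there, and injectivity radius bounded below. Extending both structures over the rest of $Z$ shows that $Z$ is \emph{geometrically bounded}, or tame in the terminology of \cite{Sikorav}. So is every covering space of $Z$.

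\subsection{Cutting the end}\label{sec-cut}

We treat two situations together. In each there is a finite Galois cover $\widehat Y\to Y$ with group $G$, and a locally free action of a torus $T$ on $\widehat Y$ which is normalised by $G$. The group $G$ acts freely on $\widehat Y/T$. We put $\Gamma=T\rtimes G$ and $B=\widehat Y/\Gamma$.

\begin{enumerate}
\item[(a)] $Y$ is Seifert fibred over $B$. We take $\widehat Y=Y$ if the fibres can be oriented coherently, and otherwise the double cover on which they can. The circle $T$ rotates the fibres. In the second case $G=\Z/2$ acts on $T$ by inversion.
\item[(b)] $Y$ is the mapping torus of an element $\phi\in\SL(2,\Z)$ of finite order $m$. We take $\widehat Y=T^2\times\R/\Z$, with $T=T^2$ acting by translation and $G$ generated by $(y,t)\mapsto(\phi y,t+1/m)$. Here $B$ is a circle.
\end{enumerate}

In both cases there is a $G$-invariant Delzant polytope $\Delta\subset\ft^*$ with the origin in its interior. In case (a) it is an interval. In case (b), in a suitable integral basis, it is a square if $m=1,2,4$, and the hexagon with vertices $\pm(1,0),\pm(0,1),\pm(1,1)$ if $m=3,6$. We will rescale $\Delta$ below. Let $S$ be the corresponding toric K\"ahler manifold, on which $\Gamma$ acts by holomorphic isometries. Thus $S$ is $\CP^1$, $\CP^1\times\CP^1$ or the del Pezzo surface of degree six.

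Choose a $\Gamma$-invariant metric on $\widehat Y$, and an invariant connection on the vertical tangent bundle of $S^*\widehat Y$. These descend to $Y$, and we use them in Lemma~\ref{lem-end}. The metric gives a connection form $\theta\in\Omega^1(\widehat Y,\ft)$. Let $N\subset T^*\widehat Y$ be the annihilator of the orbits, so that $N/\Gamma=T^*B$. We write covectors as $\xi+\langle\nu,\theta\rangle$ with $\xi\in N$ and $\nu\in\ft^*$, and put $s=|\xi|$. Then
\[
\lambda=\lambda_B+\langle\nu,\theta\rangle ,
\]
where $\lambda_B$ is the tautological form of $T^*B$. Note that $\Gamma$ acts freely on $N\setminus0$, because the stabiliser of a point of an exceptional fibre acts faithfully by rotations on the normal plane. So $T^*B\setminus0$ is a manifold.

Since $\tau$ is the curvature of an invariant connection, there is a $\Gamma$-equivariant map $h\colon S^*\widehat Y\to\ft^*$ with $\iota_K\tau=-\dd\langle h,K\rangle$ for $K\in\ft$. It is obtained by evaluating the connection form on the lifted action. A moment map for $\dd\lambda+\tau$ is then
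\[
\mu=\nu+h .
\]
Take $R>R_0$ and cut $h$ off radially between $r=R$ and $r=R/2$, so that $\mu$ is defined on all of $T^*\widehat Y$ and is unchanged where $r\geq R$. The fibre derivative of $\mu-\nu$ is $O(R^{-1})$. We fix $R$ so large that $(\xi,\mu)\colon T^*\widehat Y\to N\times\ft^*$ is a diffeomorphism. We then rescale $\Delta$ so that $\frac12\Delta$ contains the closed ball of radius $R+\max|h|$. In particular, $\mu$ maps both $\{r\leq R\}$ and $\{\nu=0\}$ into $\frac12\Delta$.

Let $\overline X{}'\to\overline X$ be the connected cover, possibly infinite, which corresponds to the image of $\pi_1(Y)$. Let $Z'\to Z$ be the induced cover of the twistor space. The end $\{r>R_0\}$ over $Y$ lifts diffeomorphically to $Z'$. We fix one such lift and put
\[
Z_0=Z'\setminus\{r>R\}.
\]
This is connected and has compact boundary. It contains any other ends that $Z'$ may have.

We now make the symplectic cut along $\Delta$ \cite{Lerman,LMTW}. That is, in $\{r\geq R\}\subset T^*\widehat Y$ we keep only $\mu^{-1}(\Delta)$, and over each face of $\Delta$ we collapse the orbits of the corresponding subtorus. We divide by $G$ and attach the result to $Z_0$. The coordinates $(\xi,\mu)$ identify the attached piece with the complement of $\{r<R\}$ in
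\[
P=(N\times S)/\Gamma .
\]
In this way we obtain a connected symplectic orbifold. In case (b) it is smooth. In case (a) its singular points are represented by a zero covector along an exceptional fibre together with a pole of $S$, so there are finitely many. By \cite[Theorem~3.3]{CFM}, an isolated singularity of a symplectic orbifold can be resolved without changing the symplectic form outside a small neighbourhood. We do this, and call the resulting symplectic 6-manifold $(M,\omega)$.

For large $s_0>R$, the set $U=\{s>s_0\}\subset P$ is an open subset of $M$. It is a fibre bundle
\[
q\colon U\longrightarrow\{s>s_0\}\subset T^*B
\]
with fibre $S$, and $M\setminus(U\cup Z_0)$ has compact closure. Choose a dilation-invariant almost complex structure $J_B$ on $T^*B\setminus0$ which is compatible with $\dd\lambda_B$, preserves the contact distribution on the level sets of $s$, and sends $s\partial_s$ to the Reeb field. Then
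\begin{equation}\label{eq-psh}
-\dd(\dd s\circ J_B)=\dd\lambda_B .
\end{equation}
The connection $\theta$ splits $TU$ into vertical and horizontal parts. Let $J_0$ be the sum of the complex structure of $S$ and $J_B$.

\begin{lemma}\label{lem-tame}
If $s_0$ is large enough, then $\omega$ tames $J_0$ on $U$.
\end{lemma}

\begin{proof}
On $U$ we have
\[
\omega=q^*\dd\lambda_B+\dd\langle\mu,\theta\rangle+\tau',
\qquad \tau'=\tau-\dd\langle h,\theta\rangle .
\]
The second term extends smoothly over the collapsed locus as the usual coupling form. It is the K\"ahler form of $S$ on the vertical spaces and $\langle\mu,\dd\theta\rangle$ on the horizontal spaces, and it has no mixed part. We measure with the sum of the metric of $S$ and a cone metric on $T^*B\setminus0$. Then $\langle\mu,\dd\theta\rangle=O(s^{-1})$, and it is enough to prove that $\tau'=O(s^{-1})$ as well.

The form $\tau'$ is invariant under $\Gamma$ and under dilations, and $\iota_K\tau'=0$ for $K\in\ft$. So it is a smooth form in the variables $b=[\xi/s]\in S^*B$ and $\zeta=\nu/s$. On $U$ the function $\nu$ is bounded, so $(b,\zeta)$ ranges over a bounded set. Both $\dd b$ and $\dd s/s$ are $O(s^{-1/2})$. Differentiating $\mu=s\zeta+h(b,\zeta)$ gives
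\[
(s+\partial_\zeta h)\,\dd\zeta=\dd\mu-\nu\,\frac{\dd s}{s}-\partial_bh\,\dd b ,
\]
and so $\dd\zeta=O(s^{-1})$. Hence $\tau'=O(s^{-1})$.
\end{proof}

We extend $J_0$ to a tame almost complex structure on $M$. Outside a compact subset of $Z_0$ we take it to be the geometrically bounded structure of \S\ref{sec-ends}.

We will also need some closed forms on $M$.

\begin{lemma}\label{lem-forms}
There is a closed 2-form $\vartheta$ on $M$ which vanishes on $Z_0$ and represents the K\"ahler class on each fibre of $q$. Moreover, each class in $H^1(B;\R)$ is represented by a closed 1-form $\alpha$ such that $\alpha\wedge\vartheta$ extends from $U$ to a closed 3-form on $M$.
\end{lemma}

\begin{proof}
Let $f\colon\Delta\to\R$ be smooth and $G$-invariant, equal to $0$ near $\frac12\Delta$ and to $1$ near $\partial\Delta$. The form $\dd\langle f(\mu)\mu,\theta\rangle$ agrees with the coupling form near the collapsed locus. So it is smooth on the orbifold $P$, and differs from the coupling form by an exact form. It vanishes near $\{r\leq R\}$. After subtracting exact forms supported near the singular points, we may assume that it also vanishes near those points. It then defines the required form $\vartheta$ on $M$.

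Represent the given class by a closed form $\alpha$ which vanishes near the cone points of $B$, and pull it back to $P$. The product $\alpha\wedge\vartheta$ extends by zero over $Z_0$ and the exceptional sets of the resolution.
\end{proof}

\subsection{Holomorphic spheres}\label{sec-spheres}

By a \emph{ruling} of $S$ we mean $S$ itself if $S=\CP^1$, one of the two usual rulings if $S=\CP^1\times\CP^1$, and one of the three pencils of conics if $S$ is the del Pezzo surface. Fix a component $U_+$ of $U$. Let $A\in H_2(M;\Z)$ be the class of a smooth member of a ruling of a fibre in $U_+$. The fibres have trivial normal bundle, so
\[
c_1(A)=2,\qquad \int_A\vartheta>0 .
\]
An \emph{$A$-curve} is a stable holomorphic map of genus zero in the class $A$. We call it \emph{smooth} if its domain is a single sphere and it is not a multiple cover, and \emph{degenerate} otherwise. Fix $s_1>s_0$, and let $U^\circ\subset U_+$ be the open set where $s>s_1$ and $\mu$ lies in the interior of $\Delta$.

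\begin{proposition}\label{prop-curves}
There is an $\omega$-tame almost complex structure $J$ on $M$ with the following properties.
\begin{enumerate}
\item The $A$-curves which meet a given compact subset of $M$ form a compact space.
\item The smooth $A$-curves form an oriented 4-manifold $\mathcal M$. We write $\mathcal C\to\mathcal M$ for the universal 2-sphere bundle and $\ev\colon\mathcal C\to M$ for the evaluation map.
\item The images of the degenerate $A$-curves belong to countably many smooth families of finite unions of spheres, each family having dimension at most $2$.
\item Every $A$-curve which meets $U^\circ$ is smooth and lies in a fibre of $q$. Over $U^\circ$, the map $\ev$ is an orientation-preserving covering of finite degree $n\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first confine the curves. Since $\int_A\vartheta>0$, every $A$-curve meets $M\setminus Z_0$. The monotonicity lemma \cite[\S4.3]{Sikorav} gives a positive lower bound for the area, in a ball of fixed small radius, of a closed holomorphic curve through its centre. By geometric boundedness the bound is uniform over $Z_0$, and over all $J$ which are sufficiently $C^0$-close to $J_0$. An $A$-curve is connected and has symplectic area $\omega(A)$. So there is an $\ell$ such that, for all these $J$, no $A$-curve meets
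\[
Z_\ell=\{z\in Z_0:\operatorname{dist}(z,\partial Z_0)\geq\ell\}.
\]
The open set $O=M\setminus(Z_\ell\cup\{s\geq s_1\})$ has compact closure. From now on $J$ is a smooth small perturbation of $J_0$ which equals $J_0$ outside $O$.

We claim that a $J$-holomorphic sphere $u$ which meets $\{s\geq s_1\}$ lies in a fibre of $q$. Let $s_2\geq s_1$ be the maximum of $s\circ u$, and put $w=s\circ u-s_2\leq0$. Near the image of a maximum point, $J-J_0$ and its first derivatives are bounded by a multiple of $\max(s_1-s,0)$, and along $u$ this is at most $-w$. By \eqref{eq-psh}, the form $-\dd(\dd s\circ J_0)$ is non-negative on $J_0$-complex lines. So in a local holomorphic coordinate $t_1+it_2$,
\[
(\partial_1^2+\partial_2^2)w=-\dd(\dd s\circ J)(\partial_1u,J\partial_1u)\geq Cw
\]
for a constant $C\geq0$. By the strong maximum principle, $w$ vanishes near the maximum point. Hence $s\circ u\equiv s_2$. Now $q\circ u$ is a $J_B$-holomorphic sphere in an exact symplectic manifold, so it is constant. This proves the claim.

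It follows that each $A$-curve lies either in $O$ or in a single fibre on which $s\geq s_1$. The curves meeting a given compact set therefore all lie in another compact set, and part 1 follows from Gromov compactness.

Next consider the $A$-curves in the fibres. They have anticanonical degree $2$ in $S$. An irreducible curve of degree $2$ is a smooth member of a ruling. Curves of degree $1$ occur only on the del Pezzo surface, where they are the six components of the toric boundary. So degenerate $A$-curves in fibres occur only in case (b). They lie over $\partial\Delta$, and are locally parametrised by the surface $T^*B$. Through each point of $U^\circ$ there passes exactly one $A$-curve for each ruling whose class in $M$ is $A$. The number $n$ of such rulings is constant on $U_+$, and positive by the choice of $A$.

Let $u$ be a smooth member of a ruling. Since $q$ is holomorphic, the linearised Cauchy--Riemann operator preserves $u^*TS\subset u^*TM$. There it is the Dolbeault operator of $\mathcal O(2)$ or $\mathcal O(2)\oplus\mathcal O$. On the quotient it induces the linearisation at the constant map $q\circ u$, which is the standard operator on a trivial bundle. Both operators are surjective, so $u$ is regular. The derivative of $\ev$ along $u$ is block triangular, and its diagonal blocks are complex linear isomorphisms. This remains so as the off-diagonal part of the operator is scaled to zero, at which point the operator is complex linear. So $\ev$ is an orientation-preserving local diffeomorphism along $u$. This proves part 4, and also parts 2 and 3 for curves in the fibres.

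For curves in $O$ we use the standard theory of \cite[Chapters~3 and~6]{MS}. For generic $J$, the simple stable maps of genus zero in $O$ with Chern number $k$ and $e$ nodes form countably many manifolds of dimension $2k-2e$. (The perturbations used to prove this are supported near the curves, so they can be made in $O$.) Taking $k=2$ and $e=0$, with the usual orientation, gives part 2. We also see that every simple sphere in $O$ has non-negative Chern number. Now any $A$-curve has the same image as a simple stable map, and $A$ is a combination of the classes of the components of that map with positive integer coefficients \cite[Proposition~6.1.2]{MS}. So $k\leq2$. If the $A$-curve is degenerate, then either $e\geq1$, or it covers a single sphere with multiplicity at least two and $k=1$. In both cases $2k-2e\leq2$, which proves part 3.
\end{proof}

\subsection{Completing the proofs}\label{sec-finish}

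Case (a) of the following proposition is Theorem~\ref{thm-seifert}.

\begin{proposition}\label{prop-main}
Let $(X,g)$ be conformally compact with symplectic twistor space, and let $Y\to B$ be a boundary component as in \textup{(a)} or \textup{(b)}. Then $\partial\overline X=Y$, the map $\pi_1(Y)\to\pi_1(\overline X)$ is surjective, and every class pulled back from $H^1(B;\R)$ extends over $\overline X$.
\end{proposition}

\begin{proof}
Suppose that $Z_0$ is not compact. Then $Z_\ell$ is non-empty, and no $A$-curve meets it. Join a point of $U^\circ$ to a point of $Z_\ell$ by a path in $M$. By part 3 of Proposition~\ref{prop-curves}, the degenerate curves lie in the images of countably many manifolds of dimension at most $4$. So we may take the path to miss them, and to be transverse to $\ev$. By part 1 its preimage in $\mathcal C$ is a compact oriented 1-manifold. By part 4 the boundary of this 1-manifold consists of $n\geq1$ points, all of the same sign. This is impossible.

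So $Z_0$ is compact. This means that $\overline X{}'$ is compact, and that its entire boundary is the chosen lift of $Y$. Hence $\partial\overline X=Y$ and the covering $\overline X{}'\to\overline X$ has degree one, which proves the first two assertions. In particular $Z_0$ is a deformation retract of $Z$, and so $H_1(Z_0;\Z)=H_1(\overline X;\Z)$.

Now let $\alpha$ be a closed 1-form on $B$ as in Lemma~\ref{lem-forms}. To show that its class extends, it suffices to show that $\int_\gamma\alpha=0$ for every loop $\gamma$ in $Y$ which is null-homologous in $\overline X$.

The set $\{\nu=0,\ s=s_1+1\}\cap U_+$ lies in $U^\circ$. It is a circle bundle over $Y$ in case (a), and a copy of $Y$ in case (b). So $\gamma$ lifts to a loop $\tilde\gamma$ in it. Shrinking $s$ to $R$ within $\{\nu=0\}$, which the cut leaves intact, moves $\tilde\gamma$ into $Z_0$, where it is null-homologous. Thus $\tilde\gamma$ is the boundary of a smooth map $F\to M$ from a compact oriented surface. We perturb this map away from $\partial F$ to make it transverse to $\ev$, and to the evaluation maps of the families in part 3. Only countably many members of those families then meet it.

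The fibre product $F'=F\times_M\mathcal C$ is an oriented surface. By part 4, its boundary is an $n$-fold cover of $\partial F$, with matching orientations. Let $Q\to F'$ be the pull-back of the sphere bundle $\mathcal C\to\mathcal M$. Then $Q$ is an oriented 4-manifold with compact boundary, and evaluation gives a map $\ev\colon Q\to M$. By part 1 the image has compact closure. Moreover, if a sequence leaves every compact subset of $Q$, then every limit point of its image lies on a degenerate $A$-curve meeting $F$. These limit points are thus contained in countably many 2-spheres.

In other words, $Q$ is a null-bordism of $\ev|_{\partial Q}$ in the sense of pseudocycles. The bordism group of pseudocycles in a smooth manifold is naturally isomorphic to its integral homology \cite{Zinger}, so $\ev_*[\partial Q]=0$ in $H_3(M;\Z)$. Each sphere in $\partial Q$ maps into a fibre of $q$, and so on $\partial Q$ the form $\alpha$ is pulled back from $\partial F'$. Using Lemma~\ref{lem-forms}, and integrating first over the spheres, we find
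\[
0=\int_{\partial Q}\ev^*(\alpha\wedge\vartheta)=n\int_\gamma\alpha\,\int_A\vartheta .
\]
Since $n$ and $\int_A\vartheta$ are positive, $\int_\gamma\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-flat}]
Suppose that a boundary component $Y$ is diffeomorphic to a flat manifold with $b_1>0$. It is orientable, so by the classification of flat 3-manifolds \cite[\S3.5]{Wolf} it is the mapping torus of an element of $\SL(2,\Z)$ of order $m\in\{1,2,3,4,6\}$. By case (b) of Proposition~\ref{prop-main}, $Y$ is the whole boundary, and the homomorphism $\pi_1(Y)\to\Z$ given by the fibration extends to a homomorphism $\pi_1(\overline X)\to\R$. Since $\pi_1(Y)$ surjects onto $\pi_1(\overline X)$, the extension also has image $\Z$. The corresponding $m$-fold cyclic cover of $X$ is conformally compact, has symplectic twistor space, and has boundary $T^3$.

We may therefore assume that $\partial\overline X=T^3$. We apply case (b) of Proposition~\ref{prop-main} to each of the three coordinate projections $T^3\to S^1$. This gives closed 1-forms $a_1,a_2,a_3$ on $\overline X$ whose restrictions represent a basis of $H^1(T^3;\R)$. Then
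\[
0\neq\int_{T^3}a_1\wedge a_2\wedge a_3=\int_{\overline X}\dd(a_1\wedge a_2\wedge a_3)=0 ,
\]
a contradiction.
\end{proof}

\end{document}
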